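# Dispersive estimates for magnetic Schrödinger operators with critically decaying fields in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-i\nabla-A)^2+V$ on $\mathbb R^n$, $n\ge2$, where $B=dA$ and $V$ are symbols of order $-2$, of any size and possibly singular at one point. We prove that $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-n/2}$ whenever $V\ge0$. No symmetry, flux condition or spectral assumption is needed, and the decay assumed of $B$ cannot be weakened even by a logarithm. More generally, for $H\ge0$ this estimate is equivalent to the same estimate for the heat semigroup. In the plane, for short-range fields of non-integer flux $\alpha$, we bound the kernel by $C|t|^{-1}\min(1,\langle x\rangle\langle y\rangle/|t|)^{\operatorname{dist}(\alpha,\mathbb Z)}$. This answers a question of Kovařík.

## 1. Introduction

### 1.1 The problem and previous results

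We study the dispersive estimate
$$\|e^{-itH}P_+\|_{L^1\to L^\infty}\le C|t|^{-n/2}\quad(t\ne0),\qquad P_+=1_{(0,\infty)}(H).\tag{1.1}$$

For $A=0$ there is an extensive theory. See Journé–Soffer–Sogge [JSS] and Yajima [Y2] for $n\ge3$, Beceanu–Goldberg [BG] for $n=3$, and Schlag [S] and Erdoğan–Green [EG] for $n=2$.

For magnetic operators, Strichartz estimates are known for $n\geq3$ and short-range $A$ [EGS, DFVV], and (1.1) is known for short times and smooth fields [Y1]. Erdoğan, Goldberg and Schlag [EGS] pointed out that the global estimate (1.1) was unknown for every $A\neq0$. To my knowledge, the best results since then are these.

* **Exactly homogeneous potentials.** Fanelli, Felli, Fontelos and Primo [F1, F2] proved (1.1) for Aharonov–Bohm type operators in the plane. Grillo and Kovařík [GK] proved improved weighted decay for the Aharonov–Bohm operator. For higher dimensions and cones, see Taira [T] and Jia–Zhang [JZ1, JZ2].
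* **Dimension three.** Beceanu and Kwon [BK] proved (1.1) when $A$ has four derivatives and decays roughly like $|x|^{-2}$. Writing $H=-\Delta+U$, they assume that zero is regular for both $-\Delta\pm U$.
* **Regular planar fields.** Kovařík [K] treated fields of order $-4-\varepsilon$ with non-integer flux $\alpha$. He found the decay rate $t^{-1-\operatorname{dist}(\alpha,\mathbb Z)}$ between $L^2$ spaces with weights $\langle x\rangle^{\pm s}$, $s>5/2$. In [K, §3.5] he asks for an $L^1\to L^\infty$ version, and in [K, §3.4] he raises the case of infinite flux.

### 1.2 Results

Let $n\ge2$ and $\Omega=\mathbb R^n\setminus\{0\}$. Let $A$ and $V$ be real and smooth on $\Omega$, and put
$$\Pi=-i\nabla-A,\qquad \mathcal H=\Pi^2+V,\qquad B_{jk}=\partial_jA_k-\partial_kA_j.$$
Let $H$ be any self-adjoint extension of $\mathcal H|_{C_c^\infty(\Omega)}$. This includes the usual operator when $A$ and $V$ are smooth on $\mathbb R^n$. We use two scale-invariant hypotheses:
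$$|\partial^\beta B(z)|+|\partial^\beta V(z)|\le C_\beta|z|^{-2-|\beta|}\quad\text{for all }\beta\text{ and }z\in\Omega,\tag{H1}$$
$$\|1_{[-\lambda^2,\lambda^2]}(H)\|_{L^2\to L^\infty}\le M\lambda^{n/2}\quad\text{for all }\lambda>0.\tag{H2}$$
The second is Bernstein's inequality, an elliptic estimate.

**Theorem 1.** *Under (H1) and (H2), the estimate (1.1) holds with a constant depending only on $n$, $M$ and $(C_\beta)$.*

**Corollary 2.** *Assume (H1).*

*(a) If $V\ge0$ and $H$ is the Friedrichs extension, then $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-n/2}$ for all $t\neq0$.*

*(b) For any $H\ge0$, this bound holds if and only if $\|e^{-tH}\|_{L^1\to L^\infty}\le C't^{-n/2}$ for all $t>0$.*

Part (a) covers long-range vector potentials of order $-1$, and planar fields of infinite flux such as $B=\langle z\rangle^{-2}$.

For potentials of either sign, (H2) follows from the usual threshold condition. We call zero *regular* if $\mathcal Hu=0$ has no nonzero solution on $\mathbb R^n$ that is bounded (for $n=2$) or tends to zero at infinity (for $n\ge3$).

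**Theorem 3.** *Let $A,V$ be smooth on $\mathbb R^n$ and satisfy (H1). Suppose that $|B|+|V|\le C\langle z\rangle^{-2-\varepsilon}$ for some $\varepsilon>0$ and that zero is regular. Then (1.1) holds.*

*If $n=2$, put $\alpha=\frac1{2\pi}\int B_{12}$ and $\mu=\operatorname{dist}(\alpha,\mathbb Z)$. Then*
$$|e^{-itH}P_+(x,y)|\le\frac C{|t|}\times\begin{cases}\min\Big(1,\dfrac{\langle x\rangle\langle y\rangle}{|t|}\Big)^{\mu},&\mu>0,\\[3mm] \min\Big(1,\dfrac{\log(2+|x|+|y|)}{\log(2+|t|)}\Big)^2,&\mu=0.\end{cases}\tag{1.2}$$
*For $n=2$, zero is automatically regular if $V\ge0$ and $(B,V)\not\equiv0$.*

The time rates in (1.2) are those of the leading terms in [K]. Theorem 3 covers every magnetic field considered there, and so answers Kovařík's question when $V$ is a symbol, in particular when $V=0$.

The decay of $B$ in (H1) is optimal.

**Proposition 4.** *Let $A\in C^\infty(\mathbb R^n)$ and $H=\Pi^2$. Suppose there are points $p_j$ with $|p_j|^2|B(p_j)|\to\infty$ and $|\nabla B(z)|\le C|B(p_j)|/|p_j|$ for $|z-p_j|\le|p_j|/2$. Then (1.1) fails.*

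For example, let $g=\langle z\rangle^{-2}\log(2+|z|^2)$. For $n=2$ take $B_{12}=g$. For $n\ge3$ take $A=g\cdot(-z_2,z_1,0,\dots,0)$ and $p_j=je_3$.

By Keel–Tao [KT], Theorem 1 gives all Strichartz estimates for $e^{-itH}P_+$, including the double endpoint when $n\ge3$. It also gives the dispersive estimate for the wave equation (Remark 5.3).

We do not optimize smoothness, so our results do not contain those for rough potentials. Some smoothness is necessary when $n\ge4$ [GV].

### 1.3 Method

We do not expand the resolvent. By scaling, it suffices to work at energy one, uniformly over the class of operators. There we expand $\delta_x$ and $\delta_y$ into wave packets, in the spirit of [CF].

A packet that misses the origin follows a straight line. A packet that hits the origin may scatter in any direction. However, it keeps its energy, and Mourre theory shows that it leaves without much delay. Consequently only a bounded number of pairs of packets contribute: those near the segment from $y$ to $x$, and those near the broken ray through the origin. For these pairs unitarity gives the sharp bound. A pseudoconformal argument handles times that are very long compared with $|y|$.

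## 2. Preliminaries

In Sections 2–5, $H$ ranges over the class $\mathcal C$ of operators satisfying (H1) and (H2) with fixed constants. **All implicit constants are uniform over $\mathcal C$.** They may depend on orders of differentiation, on fixed cutoffs, and on the arbitrary exponent $N\geq0$.

The class $\mathcal C$ is invariant under gauge transformations, complex conjugation, and the scaling $(A,V)\mapsto(\lambda^{-1}A(\cdot/\lambda),\lambda^{-2}V(\cdot/\lambda))$.

Unlabelled norms are $L^2$ norms or $L^2$ operator norms. Inner products are antilinear in the first slot. We write $\mathbb B(p,a)$ for a ball, $\Pi^\beta$ for any product of $|\beta|$ components of $\Pi$, and $\omega(a)=\min(a,1/a)$. Fix a radial $\chi\in C_c^\infty(\mathbb B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $\mathbb B(0,1)$.

### 2.1 Two gauges

On $\mathbb B(p,|p|/2)$ let $\theta_p(z)=\int_{[p,z]}A$ and $A^p=A-\nabla\theta_p$. Then
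$$A^p_j(z)=\int_0^1\tau\sum_k(z-p)_kB_{kj}(p+\tau(z-p))\,d\tau,\qquad|\partial^\beta A^p|\lesssim|p|^{-1-|\beta|}.\tag{2.1}$$

There is also a gauge on all of $\Omega$ in which
$$z\cdot A=0,\qquad|\partial^\beta A(z)|\lesssim|z|^{-1-|\beta|}\big(1+\big|\log|z|\big|\big).\tag{2.2}$$
To obtain it, first remove the radial component of $A$ by integrating along rays from the unit sphere. Then $A$ is a family of one-forms $a(r)$ on $S^{n-1}$. By (H1), $r\partial_ra$ is bounded together with all its angular and $r\partial_r$ derivatives.

Since $da(1)=B|_{S^{n-1}}$, the Hodge decomposition gives an angular gauge transformation after which $a(1)$ is bounded in $C^\infty$. When $n=2$, we also multiply by $e^{ik\theta}$ to reduce the harmonic part to $c\,d\theta$ with $0\le c<1$. This proves (2.2), which we assume through Section 5.

### 2.2 Elliptic estimates

By (2.1), the usual interior elliptic estimates hold uniformly on $\mathbb B(p,a)$, $a\le|p|/2$, with $\Pi$ in place of $\nabla$. Summing over balls gives
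$$\|\langle z\rangle^N\Pi^\beta u\|_{L^2(|z|\ge1)}\lesssim\sum_{j\le k}\|\langle z\rangle^N\mathcal H^ju\|,\qquad|\beta|\le2k.\tag{2.3}$$

Call $\sum c_\beta\Pi^\beta$ an *exterior operator* if its coefficients vanish for $|z|\le1$ and are bounded with all derivatives. By (2.3), exterior operators of order at most two are $H$-bounded.

If $u,\mathcal Hu\in L^2$ and $u$ vanishes near $0$, then cutting off and mollifying shows that $u\in\operatorname{Dom}H$. Hence:

**(D)** If $u,\mathcal Hu\in L^2$ and $u$ agrees near $0$ with an element of $\operatorname{Dom}H$, then $u\in\operatorname{Dom}H$.

For $y\in\Omega$ define
$$m_\lambda(y)=\sup\big\{|u(y)|:\ u\in\operatorname{Dom}H^n,\ \lambda^{n/2}\|(\lambda^{-2}H+i)^nu\|\le1\big\},\qquad m=m_1.$$
Then
$$m_\lambda\lesssim1,\qquad m_{\lambda'}\le\omega(\lambda'/\lambda)^{-2n}m_\lambda,\qquad m(y)\gtrsim1\ \text{ for }|y|\ge1.\tag{2.4}$$
The first bound follows from (H2) by a dyadic decomposition of the spectrum. The second follows from the spectral theorem. For the third, test with $e^{i\theta_y}\chi(4(\cdot-y))$.

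We also have the local bound
$$|u(y)|\lesssim m(y)\sum_{j\le n}\|H^ju\|_{L^2(\mathbb B(y,4))},\qquad u\in\operatorname{Dom}H^n.\tag{2.5}$$
For $|y|\ge1$ this is an interior estimate. For $|y|<1$, apply the definition of $m$ to $\chi u$, using (D), and bound the commutator terms by interior estimates.

If $F$ is bounded with compact support, then $F(H)$ has a kernel that is smooth on $\Omega\times\Omega$. By (2.5) and duality, for any weight $h$,
$$\|h\,F(H)(\cdot,y)\|\lesssim m(y)\sum_{j\le n}\|h\,H^jF(H)1_{\mathbb B(y,4)}\|.\tag{2.6}$$

**Lemma 2.1.** *Let $\varrho_1=\chi+(1-\chi)|z|$ and $\varrho_L=\varrho_1(\cdot/L)$ for $L\ge1$. For $F\in C_c^\infty((-10,10))$ and integers $N\geq 0$,*
$$\|\varrho_L^NF(H)\varrho_L^{-N}\|\lesssim\|F\|_{C^{N+2}}.$$

*Proof.* Let $\varrho=\varrho_L/(1+\eta\varrho_L)$ with $0<\eta<1$. By (D), $\varrho$ preserves $\operatorname{Dom}H$. Moreover $[H,\varrho^N]=Q\varrho^{N-1}$, where $Q$ is a first-order exterior operator, uniformly in $L$ and $\eta$.

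For $\mathcal R=(H-\zeta)^{-1}$ with $\zeta$ in a bounded set,
$$\varrho^N\mathcal R\varrho^{-N}=\mathcal R+\mathcal RQ\,\varrho^{N-1}\mathcal R\varrho^{-N},\qquad\|\mathcal RQ\|\lesssim|\operatorname{Im}\zeta|^{-1}.$$
By induction, $\|\varrho^N\mathcal R\varrho^{-N}\|\lesssim|\operatorname{Im}\zeta|^{-N-1}$. Apply the Helffer–Sjöstrand formula and let $\eta\to0$. ∎

## 3. Uniform local decay

We use two known results.

**Ikebe–Uchiyama [IU].** Let $A,V$ be real and smooth near infinity, with $|B|+|V|=o(1/|z|)$. If $E>0$, every square-integrable solution of $\mathcal Hu=Eu$ near infinity vanishes near infinity.

**Hunziker–Sigal–Soffer [HSS, Theorem 1.1].** Let $H,G$ be self-adjoint. Suppose that all iterated commutators $\operatorname{ad}_G^kf(H)$, $f\in C_c^\infty(\mathbb R)$, are bounded. Suppose also that $1_I(H)\,i[H,G]\,1_I(H)\ge\theta\,1_I(H)$ on an open interval $I$. Then for $g\in C_c^\infty(I)$, $0<\vartheta<\theta$ and $s>0$, uniformly in $a\in\mathbb R$,
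$$\|1_{G<a+\vartheta s}\,e^{-isH}g(H)\,1_{G>a}\|\le C_Ns^{-N}.$$

**Lemma 3.1.** *As $\delta\to0$, $\|\langle z\rangle^{-1}1_{[E-\delta,E+\delta]}(H)\|\to0$ uniformly in $H\in\mathcal C$ and $E\in[1/4,4]$.*

*Proof.* Otherwise there are $H_j\in\mathcal C$, $E_j\to E\in[1/4,4]$, and unit vectors $u_j\in\operatorname{Ran}1_{[0,5]}(H_j)$ with
$$\|(H_j-E_j)u_j\|\to0,\qquad\|\langle z\rangle^{-1}u_j\|\ge c>0.$$
By (2.2) and (H1), along a subsequence the coefficients converge in $C^\infty_{\rm loc}(\Omega)$, and $u_j\to u$ in $L^2_{\rm loc}(\Omega)$.

By (H2) the $u_j$ are uniformly bounded, so the convergence holds in $L^2_{\rm loc}(\mathbb R^n)$. Thus $u\ne0$, $u\in L^2$, and $\mathcal H_\infty u=Eu$ on $\Omega$, where the limiting fields satisfy (H1). This contradicts [IU] and unique continuation on the connected set $\Omega$. ∎

From now on $\phi\in C_c^\infty((1/4,4))$ is real.

**Proposition 3.2.** *For $L\ge1$ and $s\neq0$,*
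$$\|1_{|z|\le L}\,e^{-isH}\phi(H)\,1_{|z|\le L}\|\lesssim(L/|s|)^N.\tag{3.1}$$

*Proof.* We may assume $s\ge1$. Let $Y=(1-\chi)z$, let $\Phi_\tau$ be its flow, and put $G=\frac12(Y\cdot\Pi+\Pi\cdot Y)$. Since $Y\cdot A=0$,
$$e^{i\tau G}u=(\det d\Phi_\tau)^{1/2}\,u\circ\Phi_\tau,\qquad\partial_\tau\Phi_\tau^*A=\Phi_\tau^*(\iota_YB).$$

For $|\tau|\le1$, the map $\Phi_\tau$ is the identity on $|z|\le1$ and a dilation on $|z|\ge6$. By (H1), (2.3) and (D), $e^{i\tau G}$ preserves $\operatorname{Dom}H$, and
$$e^{i\tau G}He^{-i\tau G}=H+Q_\tau.$$
Here $Q_\tau$ and all its $\tau$-derivatives are second-order exterior operators. Differentiating the resolvent at $\tau=0$ gives $\|\operatorname{ad}_G^k(H-\zeta)^{-1}\|\lesssim|\operatorname{Im}\zeta|^{-k-1}$ for bounded $\zeta$. By the Helffer–Sjöstrand formula, every $\operatorname{ad}_G^kf(H)$ is uniformly bounded.

For $|z|\ge2$ we have
$$i[H,G]=2\Pi^2+b\cdot\Pi+\Pi\cdot b-z\cdot\nabla V,\qquad b_j=\sum_kz_kB_{kj}.$$
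Therefore $i[H,G]=2H-2\chi H+\langle z\rangle^{-1}Q$, with $Q$ exterior of order two. For $u\in\operatorname{Ran}1_{[0,5]}(H)$ this gives
$$\langle u,i[H,G]u\rangle\ge2\langle u,Hu\rangle-C\|u\|\,\|\langle z\rangle^{-1}u\|.$$
By Lemma 3.1, the Mourre inequality holds with $\theta=1/4$ on every interval $(E-\delta,E+\delta)$, $E\in[1/4,4]$, with $\delta$ independent of $H$.

A partition of unity and [HSS] now give
$$\|1_{G<s/16}\,e^{-isH}\phi(H)\,1_{G>-s/16}\|\lesssim s^{-N}.\tag{3.2}$$
The constant is uniform over $\mathcal C$. Indeed, for any sequence $H_j\in\mathcal C$, the pair $\bigoplus H_j,\bigoplus G_j$ also satisfies the hypotheses of [HSS].

Choose $\psi\in C_c^\infty((1/4,4))$ equal to $1$ on $\operatorname{supp}\phi$. Since $\langle z\rangle\lesssim L\varrho_L$, (2.3) and Lemma 2.1 give $\|G^N\psi(H)1_{|z|\le L}\|\lesssim L^N$. Hence
$$\|1_{|G|\ge s/16}\,\psi(H)1_{|z|\le L}\|\lesssim(L/s)^N.$$
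Writing $\phi=\psi\phi\psi$ and combining this with (3.2) proves (3.1). ∎

In particular, by scaling, the positive spectrum of $H$ is purely absolutely continuous.

Let $K(s,x,y)$ be the kernel of $e^{-isH}\phi(H)$. Put $u(s)=K(s,\cdot,y)$ and $r=1+|y|$. For $s\ge1$, (2.6), Proposition 3.2 and Lemma 2.1 give
$$\|1_{|z|\le L}H^ju(s)\|\lesssim m(y)\Big(\frac{L+r}s\Big)^N,\qquad\|\langle z\rangle^NH^ju(s)\|\lesssim m(y)\,r^Ns^{N+2}.\tag{3.3}$$
Applying (2.5) at $x$, we obtain
$$|K(s,x,y)|\lesssim m(x)m(y)\min\Big\{\Big(\frac{|x|+r}s\Big)^N,\ s^2\Big(\frac{rs}{\langle x\rangle}\Big)^N\Big\}.\tag{3.4}$$

## 4. Wave packets

Define
$$\Gamma=\Gamma(T,x,y)=\omega\Big(\frac{|x-y|}T\Big)+\omega\Big(\frac{|x|+|y|}T\Big).$$

**Proposition 4.1.** *Fix $0<\epsilon<1$. If $T\ge1$ and $T^\epsilon\le|y|\le|x|$, then*
$$|K(T,x,y)|\lesssim_\epsilon T^{-n/2}\big(\Gamma^N+T^{-N}\big).$$

The proof occupies this section. Put
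$$\sigma=\min(|y|,T),\qquad R=\sqrt\sigma,\qquad\ell(s)=\frac{s+\sigma}R.$$
The number $\ell(s)$ is the width of a packet at time $s$. We have
$$R^2\le T\le R^{2/\epsilon},\qquad\ell(0)=R,\qquad\ell(T)\le\frac{2T}R,\qquad\int_0^\infty\ell^{-2}\,ds=1.$$
Errors that are $O(R^{-N})$ for every $N$ are therefore harmless. By (3.4) we may assume that $R$ is large and that
$$|x|\ge TR^{-1/2}.\tag{4.1}$$

### 4.1 Packets and their orthogonality

For a line $\gamma(s)=\gamma(0)+sv$ and a time $s\in[0,T]$, define the symmetric operators
$$X=\frac{z-\gamma(s)}{\ell(s)},\qquad\Xi=\ell(s)\Pi-\frac{z-\gamma(-\sigma)}{2R}.$$
They satisfy
$$\Pi=\frac v2+\frac X{2R}+\frac\Xi\ell.\tag{4.2}$$

A function $g\in C_c^\infty$ supported in $|z|\ge\ell(s)$ is a *$(\gamma,s)$-packet* if $\|Wg\|\lesssim1$ for every product $W$ of components of $X$ and $\Xi$, including $W=1$. The constant may depend on the number of factors.

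If $|\gamma(s)|\ge16\ell(s)$, define the *standard packet*
$$g_{\gamma,s}(z)=\ell^{-n/2}\chi(X)\exp i\Big(\theta_{\gamma(s)}(z)+\frac v2\cdot(z-\gamma(s))+\frac{|z-\gamma(s)|^2}{4(s+\sigma)}\Big).$$
The operator $\Xi$ acts on its amplitude as $-i\nabla_X-\ell A^{\gamma(s)}$. By (2.1), $g_{\gamma,s}$ is therefore a packet, uniformly in $v\in\mathbb R^n$.

Packets have two basic properties.

**(P1)** *If $g$ is a packet, so is $R\langle v\rangle^{-1}(H-|v|^2/4)g$.*

This follows from (4.2), from $\ell\ge R$, and from the bound $\ell^{2+|\beta|}|\partial^\beta V|\lesssim1$ on the support of $g$.

**(P2)** *If $g$ is a $(\gamma,s)$-packet and $g'$ is a $(\gamma',s)$-packet, then*
$$|\langle g',g\rangle|\lesssim(1+d(\gamma,\gamma'))^{-N},\qquad d(\gamma,\gamma')=\max_{0\le\tau\le T}\frac{|\gamma(\tau)-\gamma'(\tau)|}{\ell(\tau)}.$$

To see this, let $S,S'$ be symmetric operators whose difference is a constant $c$. Then
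$$c^N\langle g',g\rangle=\sum_k\binom Nk(-1)^k\langle S'^kg',S^{N-k}g\rangle.\tag{4.3}$$
Apply this to the components of
$$X'-X=\frac{(\gamma-\gamma')(s)}{\ell(s)},\qquad\Xi-\Xi'=\frac{(\gamma-\gamma')(-\sigma)}{2R}.$$
The identity
$$\frac{(\gamma-\gamma')(\tau)}{\ell(\tau)}=\frac{(\gamma-\gamma')(-\sigma)}{\ell(\tau)}+R(v-v')$$
shows that $d(\gamma,\gamma')\le|X-X'|+2|\Xi-\Xi'|$. This proves (P2).

### 4.2 Propagation away from the origin

Let $\mathcal V=\{v:1/2\le|v|\le5\}$.

**Lemma 4.2.** *Let $v\in\mathcal V$, $16\le D\le R$ and $s_0,s_1\in[0,T]$. Suppose that $|\gamma(s)|\ge D\ell(s)$ on the interval $I$ between $s_0$ and $s_1$. Then*
$$e^{-i(s_1-s_0)H}g_{\gamma,s_0}=g+O_{L^2}(D^{-N}),$$
*where $g$ is a $(\gamma,s_1)$-packet supported in $|z-\gamma(s_1)|\le D\ell(s_1)/4$. The same statement holds with an additional factor $\phi(H)$ on the left.*

*Proof. Step 1: a gauge along the tube.* For $s\in I$ and $|X|\le D/2$, let $Z(s,X)=\gamma(s)+\ell(s)X$. Then $|Z|\ge|\gamma(s)|/2$, and $\partial_sZ=v+X/R$ is bounded. Define
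$$\Theta(s,X)=\theta_{\gamma(s_0)}(Z(s_0,X))+\int_{s_0}^sA(Z)\cdot\partial_\tau Z\,d\tau,$$
$$a=\ell A(Z)-\nabla_X\Theta,\qquad q=\ell^2V(Z).$$
All $X$-derivatives of $q$ are bounded by (H1). All $X$-derivatives of $a(s_0,\cdot)$ are bounded by (2.1). Direct differentiation gives
$$\partial_sa_j=\ell\sum_k\partial_sZ_k\,B_{kj}(Z),\qquad\text{so}\qquad|\partial_X^\beta\partial_sa|\lesssim\frac{\ell(s)}{|\gamma(s)|^2}.$$

Let $s_*$ minimize $|\gamma|$ on $I$, and put $d_*=|\gamma(s_*)|\ge1$. On $I$ we have $|\gamma(s)|\gtrsim d_*+|s-s_*|$ and $\ell(s)\le d_*/D+|s-s_*|/R$. Hence
$$\int_I\frac{\ell}{|\gamma|^2}\,ds\lesssim\frac1D+\frac{\log(1+T)}R\lesssim1.$$
So $a$ and all its $X$-derivatives are uniformly bounded.

*Step 2: the equation in the tube.* Let $S=|z-\gamma(-\sigma)|^2/(4(s+\sigma))$. It satisfies $\partial_sS+|\nabla S|^2=0$, $2\nabla S=\partial_sZ$ and $\Delta S=n\ell'/(2\ell)$. Therefore
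$$e^{-iS}(i\partial_s-\mathcal H)e^{iS}=i\Big(\partial_s+\partial_sZ\cdot\nabla+\frac{n\ell'}{2\ell}\Big)+A\cdot\partial_sZ-\mathcal H.$$
Define the isometry $(\mathcal U_sf)(Z(s,X))=\ell^{-n/2}e^{iS+i\Theta}f(X)$, and put $\mathcal L_s=(-i\nabla_X-a)^2+q$. Then
$$(i\partial_s-\mathcal H)\,\mathcal U_sf=\mathcal U_s(i\partial_s-\ell^{-2}\mathcal L_s)f,\qquad\Xi\,\mathcal U_sf=\mathcal U_s(-i\nabla_X-a)f.\tag{4.4}$$

*Step 3: an approximate solution.* Multiply $a$ and $q$ by $\chi(4X/D)$, and solve
$$i\partial_sf=\ell^{-2}\mathcal L_sf\ \text{ on }\mathbb R^n,\qquad f(s_0)=\chi.$$
The operator $\mathcal L_s$ is symmetric. Its commutator with a monomial of degree $k$ in $(X,\nabla_X)$ is a combination, with bounded coefficients, of monomials of degree at most $k$. Since $\int\ell^{-2}\,ds\le1$, Gronwall's inequality shows that $f(s)$ is bounded in the Schwartz class.

Put $g(s)=\mathcal U_s(\chi(8X/D)f(s))$. By (4.4), $g(s)$ is a packet and
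$$\|(i\partial_s-H)g(s)\|\lesssim\ell^{-2}D^{-N}.$$
Also $g(s_0)$ equals $g_{\gamma,s_0}$ up to a constant phase. Duhamel's formula proves the first assertion.

For the second, replace $\phi$ by its Taylor polynomial of degree $N-1$ at $|v|^2/4$. By (P1) and the spectral theorem, $\phi(H)g$ is a packet with the same support, up to an error $O(R^{-N})$. ∎

### 4.3 Proof of Proposition 4.1

For $v,v'\in\mathbb R^n$ put
$$\gamma(s)=y+sv,\qquad\gamma'(s)=x+(s-T)v',\qquad J(v,v')=\langle g_{\gamma',T},\,e^{-iTH}\phi(H)\,g_{\gamma,0}\rangle.$$
These packets are defined because $|y|\ge R^2$ and (4.1) holds. Fourier inversion gives
$$K(T,x,y)=(4\pi)^{-2n}(T+\sigma)^{n/2}\iint J(v,v')\,dv\,dv'.\tag{4.5}$$

By (P1), $\|1_{[1/4,4]}(H)g_{\gamma,0}\|\lesssim(R\langle v\rangle)^{-N}$ for $v\notin\mathcal V$, and likewise for $v'$. So we may restrict the integral to $\mathcal V^2$. On $\mathcal V^2$, apply (4.3) with $S=R(H-|v|^2/4)$ and $S'=R(H-|v'|^2/4)$. These commute with the evolution, so (P1) gives
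$$|J(v,v')|\lesssim\big(1+R\,\big||v|-|v'|\big|\big)^{-N}.\tag{4.6}$$

Write $\hat x=x/|x|$ and $c=(|x|+|y|)/T$. The initial and final velocities of the direct ray and of the broken ray are
$$(v_*,v_*')=\Big(\frac{x-y}T,\frac{x-y}T\Big)\qquad\text{and}\qquad(v_*,v_*')=(-c\hat y,\,c\hat x).$$
With a large absolute constant $C$, let $E_D$ be the set of $(v,v')\in\mathcal V^2$ such that, for one of these two pairs,
$$|v-v_*|\le CD^2/R\qquad\text{and}\qquad|v'-v_*'|\le CD^2R/T.$$

**Claim.** *If $16\le D\le R^{1/4}$, then $|J|\lesssim D^{-N}$ on $\mathcal V^2\setminus E_D$.*

*Case 1: $|\gamma|\ge D\ell$ on all of $[0,T]$, or $|\gamma'|\ge D\ell$ on all of $[0,T]$.*

Propagate the corresponding packet over $[0,T]$ by Lemma 4.2 and use (P2). We get $|J|\lesssim D^{-N}$ unless $d(\gamma,\gamma')\le D$. At the times $T$ and $0$, the latter inequality gives
$$|y+Tv-x|\le2DT/R,\qquad|y+Tv'-x|\le DR.$$
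Then $(v,v')\in E_D$.

*Case 2: neither condition holds.*

We have $|\gamma(0)|>D\ell(0)$, and $|\gamma'(T)|>D\ell(T)$ by (4.1). Let $s$ be the first time in $[0,T]$ at which $|\gamma|=D\ell$. Let $s'$ be the last time in $[0,T]$ at which $|\gamma'|=D\ell$.

Propagate the first packet forward to $s$ and the second backward to $s'$. By Lemma 4.2,
$$J=\langle g',\,e^{-i(s'-s)H}\phi(H)\,g\rangle+O(D^{-N}),$$
where $g,g'$ have bounded norms and are supported in $|z|\le2D\max(\ell(s),\ell(s'))$. By (3.1) and (4.6), $|J|\lesssim D^{-N}$ unless
$$|s'-s|\le D^2\max(\ell(s),\ell(s'))\qquad\text{and}\qquad\big||v|-|v'|\big|\le D/R.\tag{4.7}$$

Assume (4.7). We have $|y+sv|=DR+Ds/R$, with $DR\ll R^2\le|y|$ and $D/R\ll1$. Hence $s\asymp|y|$. As $s\le T$, it follows that $s\asymp\sigma=R^2$, and so $\ell(s)\lesssim R$.

Next, $\ell(s')\le\ell(s)+|s'-s|/R$ and $D^2/R\ll1$. So (4.7) gives $|s'-s|\lesssim D^2R$ and $\ell(s')\lesssim R$. Therefore
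$$y=-sv+O(DR),\qquad x=(T-s')v'+O(DR).\tag{4.8}$$
Taking lengths and using (4.7),
$$|x|+|y|=T|v'|+(s-s')|v'|+s(|v|-|v'|)+O(DR)=T|v'|+O(D^2R).$$
Thus $|v'|=c+O(D^2R/T)$ and $|v|=c+O(D^2/R)$.

By (4.8) the directions satisfy $|\hat v+\hat y|\lesssim DR/|y|\le D/R$ and $|\hat v'-\hat x|\lesssim DR/|x|$. Since $c\le2|x|/T$, we conclude that $(v,v')\in E_D$. This proves the claim.

We have $|E_D|\lesssim D^{4n}T^{-n}$ and $|J|\lesssim1$. Summing over dyadic $D$ with $16\le D\le R^{1/4}/2$,
$$\iint_{\mathcal V^2}|J|\lesssim|E_{16}|+\sum_DD^{-4n-1}|E_{2D}|+R^{-N}\lesssim T^{-n}+R^{-N}.$$
If some $E_D$ is nonempty, then the corresponding $|v_*'|$ lies in $[1/4,6]$, so $\Gamma\ge1/6$. Otherwise only the term $R^{-N}$ is present. Inserting this in (4.5) proves Proposition 4.1. ∎

## 5. Long times and the proof of Theorem 1

Fix $y\in\Omega$, let $r=1+|y|$, and put $p(s,\xi)=s^{n/2}|K(s,s\xi,y)|$.

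**Lemma 5.1.** *There is $C_0=C_0(n)\geq2$ such that, for $1\le T_1\le T$ and $\xi\neq0$,*
$$|p(T,\xi)-p(T_1,\xi)|\lesssim m(y)\,r^{C_0}\,T_1^{-1/2}.$$

*Proof.* Let $k=n+2$, $\delta=1/(10k)$ and $C_0=(k+2)/\delta$. With $u(s)=K(s,\cdot,y)$, define for $s\ge1$
$$f(s,\xi)=s^{n/2}e^{-is|\xi|^2/4}\big(1-\chi(s^\delta\xi)\big)u(s,s\xi).$$
By (3.3) and (2.3), $f$ is smooth in $s$ with values in every Sobolev space, and $\|f(1)\|_{W^{k,2}}\lesssim m(y)r^k$.

Since $z\cdot A=0$, the computation (4.4) applies with $Z=s\xi$, $\ell=s$ and $\Theta=0$. It gives
$$i\partial_sf=s^{-2}\big((-i\nabla_\xi-a)^2+q\big)f+e,\qquad a=sA(s\xi),\quad q=s^2V(s\xi).\tag{5.1}$$

The error $e$ comes from the cutoff. It involves only $u$ and $\Pi u$ on $s^{1-\delta}\le|z|\le2s^{1-\delta}$. The derivative $-i\nabla_\xi$ corresponds to $s\Pi+sA-z/2$. Interior estimates and (3.3) therefore give
$$\|e(s)\|_{W^{k,2}}\lesssim s^k\,m(y)\,(rs^{-\delta})^{C_0}=m(y)\,r^{C_0}s^{-2}.$$

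We may multiply $a$ and $q$ by $1-\chi(2s^\delta\xi)$ without changing (5.1). By (2.2) and (H1), the coefficients of $(-i\nabla-a)^2+q$ and their derivatives up to order $k$ are then
$$O\big(s^{\delta(k+2)}(1+\log s)^2\big)=O(s^{1/2}).$$
This operator is symmetric with constant principal part, so
$$\frac d{ds}\|f\|_{W^{k,2}}\lesssim s^{-3/2}\|f\|_{W^{k,2}}+\|e\|_{W^{k,2}}.$$
Hence $\|f(s)\|_{W^{k,2}}\lesssim m(y)r^{C_0}$ for all $s\ge1$. By (5.1) and Sobolev embedding,
$$\|\partial_sf\|_{L^\infty}\lesssim m(y)\,r^{C_0}s^{-3/2}.$$

Finally, $|f|=p$ for $|\xi|\ge2s^{-\delta}$. For the remaining $\xi$, (3.4) gives $|f|\le p\lesssim m(y)r^{C_0}s^{-1}$. Integrating $\partial_sf$ from $T_1$ to $T$ completes the proof. ∎

**Proposition 5.2.** *For all $T\ge1$ and $x,y\in\Omega$,*
$$|K(T,x,y)|\lesssim T^{-n/2}\,m(x)m(y)\,\big(\Gamma^N+T^{-N}\big).$$

*Proof.* Replacing $H$ by its complex conjugate interchanges $x$ and $y$, so assume $|y|\le|x|$. If $|x|\le1$, use (3.4). Thus we may assume $|x|\ge1$, and then $m(x)\asymp1$. Put
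$$\xi=x/T,\qquad\Lambda=r+|\xi|+|\xi|^{-1}\ge3,\qquad C_1=2(C_0+N),\qquad T_1=\Lambda^{C_1}.$$

*Suppose first that $T\le T_1$.* Let $\epsilon=1/(4C_1)$, so that $\Lambda\ge T^{4\epsilon}$. Bounded $T$ is covered by (3.4), so let $T$ be large.

If $|y|\ge T^\epsilon$, then $m(y)\asymp1$ and Proposition 4.1 applies. Otherwise $r\le2T^\epsilon$, which forces $|\xi|\le T^{-2\epsilon}$ or $|\xi|\ge T^{2\epsilon}$. In these two cases the first and the second bound in (3.4), respectively, give arbitrary power decay in $T$.

*Suppose now that $T>T_1$.* Put $x_1=T_1\xi$. Then $|x_1|\ge\Lambda^{C_1-1}\ge3r$, so $\Gamma(T_1,x_1,y)\asymp\omega(|\xi|)$. The triple $(T_1,x_1,y)$ has the same $\Lambda$, so the first case applies to it. By Lemma 5.1,
$$p(T,\xi)\lesssim m(y)\big(\omega(|\xi|)^N+T_1^{-N}+\Lambda^{-N}\big)\lesssim m(y)\,\omega(|\xi|)^N\lesssim m(y)\,\Gamma(T,x,y)^N.\qquad∎$$

**Proof of Theorem 1.** We prove the stronger pointwise bound
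$$|e^{-itH}P_+(x,y)|\lesssim|t|^{-n/2}\sup_{\lambda\in\mathcal I}m_\lambda(x)m_\lambda(y),\qquad\mathcal I=\Big[|t|^{-1/2},\ |t|^{-1/2}+\frac{|x|+|y|}{|t|}\Big].\tag{5.2}$$
It implies (1.1) by (2.4). Taking adjoints, we may assume $t>0$.

Choose $\phi\geq0$ with $\sum_{j\in\mathbb Z}\phi(4^{-j}E)=1$ for $E>0$, and let $\lambda_j=2^jt^{-1/2}$. Then, with strong convergence,
$$P_+=F_0(H)+\sum_{j\ge0}\phi(H/\lambda_j^2),$$
where $0\le F_0\le1$ is supported in $[0,\lambda_0^2]$. By (2.5), (2.6) and scaling, the kernel of $e^{-itH}F_0(H)$ is $O(t^{-n/2}m_{\lambda_0}(x)m_{\lambda_0}(y))$.

The kernel of $e^{-itH}\phi(H/\lambda_j^2)$ equals $\lambda_j^nK(4^j,\lambda_jx,\lambda_jy)$, where $K$ belongs to the rescaled operator in $\mathcal C$. Consider the three points of $\mathcal I$
$$\kappa_0=\lambda_0,\qquad\kappa_1=\max\Big(\lambda_0,\frac{|x-y|}t\Big),\qquad\kappa_2=\max\Big(\lambda_0,\frac{|x|+|y|}t\Big).$$
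By Proposition 5.2 and (2.4), this kernel is bounded by a constant times
$$t^{-n/2}m_{\lambda_j}(x)m_{\lambda_j}(y)\sum_{i=0}^2\omega(\kappa_i/\lambda_j)^N\le t^{-n/2}\sum_{i=0}^2m_{\kappa_i}(x)m_{\kappa_i}(y)\,\omega(\kappa_i/\lambda_j)^{N-4n}.$$
Take $N=4n+1$ and sum over $j$. ∎

**Remark 5.3 (wave equation).** Under (H1) and (H2), for $\psi\in C_c^\infty((1/4,4))$,
$$\|e^{it\sqrt H}\psi(H/\lambda^2)\|_{L^1\to L^\infty}\lesssim\lambda^n\langle\lambda t\rangle^{-(n-1)/2}.$$
This follows by the standard subordination argument. Scale to $\lambda=1$, take $\phi=1$ on $\operatorname{supp}\psi$, and write $e^{it\sqrt E}\psi(E)=\int h_t(s)e^{-isE}\phi(E)\,ds$. Stationary phase gives $|h_t(s)|\lesssim\langle t\rangle^{-1/2}$ for $|s|\asymp|t|$, and $|h_t(s)|\lesssim(1+|s|+|t|)^{-N}$ otherwise. Finally, $\|e^{-isH}\phi(H)\|_{L^1\to L^\infty}\lesssim\langle s\rangle^{-n/2}$ by Proposition 5.2 and (H2).

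## 6. Proofs of the remaining results

We use the diamagnetic inequality: for $V\ge0$ and the Friedrichs extension on an open set, $|e^{-tH}f|\le e^{t\Delta}|f|$ (see [HS]). Constants may now depend on $H$.

### 6.1 Corollary 2

Let $H\ge0$ satisfy the heat bound. Then
$$\|e^{-tH}\|_{L^2\to L^\infty}^2=\|e^{-2tH}\|_{L^1\to L^\infty}\lesssim t^{-n/2}.$$
Taking $t=\lambda^{-2}$ gives (H2). Letting $\lambda\to0$ in (H2) shows that $\ker H=0$, so $P_+=1$ and Theorem 1 applies. With the diamagnetic inequality, this also proves (a).

Conversely, assume the dispersive bound and let $f,g\in L^1\cap L^2$. The function $\tau^{n/2}\langle g,e^{-\tau H}f\rangle$ is holomorphic for $\operatorname{Re}\tau>0$, continuous up to the boundary, and of polynomial growth. On the imaginary axis it is bounded by $C\|f\|_{L^1}\|g\|_{L^1}$. By the Phragmén–Lindelöf principle the same bound holds for $\tau>0$. ∎

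### 6.2 Theorem 3 for $n\ge3$

We may assume $\varepsilon<1$. Let $b(\lambda)$ be the norm in (H2). Since $V$ is bounded, the diamagnetic inequality shows that $b(\lambda)$ is finite, and that $b(\lambda)\lesssim\lambda^{n/2}$ for $\lambda$ bounded below. It remains to treat small $\lambda$.

For $\lambda\geq0$ put $\mathcal R_\lambda=\int_0^\infty e^{-\lambda^2t}e^{-t\Pi^2}dt$. The kernels of $\mathcal R_\lambda$ and $\mathcal R_0-\mathcal R_\lambda$ are dominated by their free counterparts. Thus
$$\|\mathcal R_\lambda\|_{L^n\to L^\infty}\lesssim\lambda^{-1},\qquad|(\mathcal R_0-\mathcal R_\lambda)(x,y)|\lesssim|x-y|^{2-n}(\lambda|x-y|)^{\varepsilon/2}.$$
In particular $\mathcal R_\lambda V\to\mathcal R_0V$ in operator norm on $L^\infty$.

The operator $\mathcal R_0V$ is compact on $L^\infty$, because it maps the unit ball to functions that are uniformly $O(\langle z\rangle^{-\varepsilon})$ and locally bounded in $C^1$. An element of $\ker(1+\mathcal R_0V)$ is a decaying solution of $\mathcal Hu=0$, so this kernel is trivial. Hence $1+\mathcal R_\lambda V$ has a uniformly bounded inverse for small $\lambda$.

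Let $u\in\operatorname{Ran}1_{[-\lambda^2,\lambda^2]}(H)$. Then $f=(H+\lambda^2)u$ lies in the same subspace, and $(1+\mathcal R_\lambda V)u=\mathcal R_\lambda f$. Therefore
$$\|u\|_{L^\infty}\lesssim\lambda^{-1}\|f\|_{L^n}\le\lambda^{-1}b(\lambda)^{1-2/n}\|f\|\le2\lambda\,b(\lambda)^{1-2/n}\|u\|.$$
This gives $b(\lambda)\lesssim\lambda^{n/2}$, and Theorem 1 applies. ∎

### 6.3 Theorem 3 for $n=2$

Let $w(r)=(2+r)^\mu$ if $\mu>0$, and $w(r)=\log(2+r)$ if $\mu=0$.

**Lemma 6.1.** *For $L>0$, $y\in\mathbb R^2$ and $u\in\operatorname{Dom}H$,*
$$|u(y)|\lesssim\min\Big(1,\frac{w(|y|)}{w(L)}\Big)\big(L^{-1}\|u\|+L\|Hu\|\big).$$

*Proof.* For $0<a\le\max(1,|y|/2)$ we have the interior estimate
$$|u(y)|\lesssim a^{-1}\|u\|_{L^2(\mathbb B(y,a))}+a\|Hu\|.\tag{6.1}$$
It settles the case $|y|\ge L$ and the case of bounded $L$. So let $L$ be large and $|y|\le L$, and put
$$Q=\frac{L^{-1}\|u\|+L\|Hu\|}{w(L)}.$$

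Use the Poincaré gauge on $\mathbb R^2$ and the coordinates $z=e^\rho(\cos\theta,\sin\theta)$. Then
$$e^{2\rho}\mathcal H=-\partial_\rho^2+(-i\partial_\theta-a(\rho,\theta))^2+e^{2\rho}V.$$
The angular mean of $a$ is the normalized flux through the disc of radius $e^\rho$, which equals $\alpha+O(e^{-\varepsilon\rho})$. As in Laptev–Weidl [LW], the lowest eigenvalue of $(-i\partial_\theta-a)^2$ is the squared distance of this mean from $\mathbb Z$.

Put $U(\rho)=\|u(\rho,\cdot)\|_{L^2(d\theta)}$ and $F(\rho)=e^{2\rho}\|Hu(\rho,\cdot)\|_{L^2(d\theta)}$. Differentiating $(U^2+\eta)^{1/2}$ twice and letting $\eta\to0$ gives, in distributions on $\rho>0$,
$$U''\ge qU-F,\qquad q=\mu^2-Ce^{-\varepsilon\rho}.$$

For some $\rho_0\ge1$, the equation $\psi''=q\psi$ has positive solutions $\psi_0\asymp e^{-\mu\rho}$ and $\psi_1\asymp w(e^\rho)$ on $[\rho_0,\infty)$. Choose $\rho_1\in[\log2L,\log4L]$ with $U(\rho_1)\lesssim L^{-1}\|u\|$. Define a third solution
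$$\psi_2(\tau)=\psi_1(\tau)\int_\tau^{\rho_1}\psi_1^{-2}.$$
Since $\mu\le1/2$, we have $\psi_2(\tau)\lesssim e^{(\rho_1-\tau)/2}/w(L)$ on $[\rho_0,\rho_1]$.

The maximum principle holds on $[\rho_0,\rho_1]$ because a positive solution exists. It gives
$$U(\rho)\le U(\rho_0)\frac{\psi_0(\rho)}{\psi_0(\rho_0)}+U(\rho_1)\frac{\psi_1(\rho)}{\psi_1(\rho_1)}+\int_{\rho_0}^{\rho_1}\psi_1(\min(\rho,\tau))\,\psi_2(\max(\rho,\tau))\,F(\tau)\,d\tau.$$
As $\psi_2/\psi_1$ decreases, the integral kernel is at most $\psi_1(\rho)\psi_2(\tau)$. By Cauchy–Schwarz,
$$\int_{\rho_0}^{\rho_1}e^{(\rho_1-\tau)/2}F\,d\tau\lesssim L\|Hu\|.$$
Thus $U(\rho)\lesssim U(\rho_0)+w(e^\rho)Q$. Using (6.1) with $a=|y|/2$, we obtain
$$|u(y)|\lesssim S+w(|y|)Q\quad\text{for }|y|\le L,\qquad S=\sup_{|z|\le2e^{\rho_0}}|u(z)|.\tag{6.2}$$

It remains to show that $S\lesssim Q$ for large $L$. If not, there are $L_j\to\infty$ and $u_j$ with $S_j=1$ and $Q_j\to0$. Then $\|Hu_j\|\to0$. By (6.2) and interior estimates, a subsequence of $u_j$ converges locally uniformly to a bounded solution of $\mathcal Hu=0$ with $S=1$. This contradicts regularity. ∎

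Lemma 6.1 with $L=1/\lambda$ gives (H2), and hence (1.1). It also gives
$$m_\lambda(y)\lesssim\min\big(1,\,w(|y|)/w(1/\lambda)\big).$$
Let $t>0$ and $|y|\le|x|$. By (5.2),
$$t\,|e^{-itH}P_+(x,y)|\lesssim\begin{cases}w(|x|)\,w(|y|)/w(\sqrt t)^2,&|x|\le\sqrt t,\\[1mm] \min\big(1,\,w(|y|)/w(t/|x|)\big),&|x|\ge\sqrt t.\end{cases}$$
For $\mu>0$ both expressions are $\lesssim(\langle x\rangle\langle y\rangle/t)^\mu$. For $\mu=0$ the first gives the required bound, and in the second case $\log(2+|x|)\gtrsim\log(2+t)$. Together with (1.1), this proves (1.2).

Finally, let $V\ge0$ and let $u$ be a bounded solution of $\mathcal Hu=0$. Then
$$\tfrac12\Delta|u|^2=|\Pi u|^2+V|u|^2\ge0.$$
A bounded subharmonic function on the plane is constant. So $|u|$ is constant, $\Pi u=0$ and $Vu=0$. Since $[\Pi_1,\Pi_2]=iB_{12}$, either $u=0$ or $B=V=0$. ∎

### 6.4 Proposition 4

Here $P_+=1$. The constant in (1.1) is invariant under translations, dilations and gauge transformations. Put $b_j=|B(p_j)|$ and
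$$B_j(z)=b_j^{-1}B(p_j+b_j^{-1/2}z).$$
Along a subsequence, $B_j$ converges in $C^1_{\rm loc}$ to a constant field $B_\infty\ne0$. The potentials in the Poincaré gauge then also converge in $C^1_{\rm loc}$.

Hence the rescaled operators satisfy $H_ju\to H_\infty u$ on the common core $C_c^\infty(\mathbb R^n)$, and $e^{-itH_j}\to e^{-itH_\infty}$ strongly. If (1.1) held for $H$, it would hold for $H_\infty$.

After a rotation, $H_\infty$ is the sum of a Landau Hamiltonian on $\mathbb R^{2k}$, $k\ge1$, and the free Laplacian on $\mathbb R^{n-2k}$. Take as initial datum a Gaussian Landau ground state times a Gaussian. The sup norm of the solution decays exactly like $t^{-(n-2k)/2}$, which contradicts (1.1). ∎
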